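\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{pro}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\cL{\mathcal{L}}
\def\cP{\mathcal{P}}
\def\cF{\mathcal{F}}
\def\qed{{}\hfill$\square$\medskip}
\title{A conformal deformation argument for the blow-up\\
of the semilinear heat equation\\ on arbitrary closed subsets of a Neumann boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\small\textbf{Abstract.} We consider positive solutions of $u_t-\Delta u=u^p$, $p>1$, in smooth planar domains with the homogeneous Neumann condition. Given any simply connected domain and any nonempty closed subset of its boundary, we prove that, after an arbitrarily small smooth deformation of the domain, this subset is exactly the blow-up set of a solution. In particular, in smooth strictly convex domains, the blow-up set can be a Cantor set of any dimension in $[0,1]$, a convergent sequence or an arc. The proof treats the conformal factor of the domain as an unknown, which compensates for infinitely many unstable modes.}

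\noindent{\small\textbf{AMS Subject Classifications:} Primary 35B44, 35K58; secondary 35R35, 35B45}

\noindent{\small\textbf{Keywords:} Semilinear heat equation, Blow-up set, Cantor set, Neumann condition, Conformal mapping, Continuity method}

\section{Introduction}

\subsection{Setting of the problem}

Let $\Omega\subset\R^2$ be a bounded domain of class $C^\infty$ and let $p>1$. We study the problem
\begin{equation}\label{eq:1}
\left\{\begin{array}{ll}
u_t-\Delta u=u^p &\mbox{in }\Omega\times(0,T),\\
\partial_n u=0 &\mbox{on }\partial\Omega\times(0,T),\\
u(\cdot,0)=u_0>0 .&
\end{array}\right.
\end{equation}
The maximal time of existence $T$ is finite, as one sees by integrating the equation over $\Omega$. The \emph{blow-up set} $S(u)$ consists of the points $x\in\overline\Omega$ such that $u$ is unbounded in every neighbourhood of $(x,T)$. It is compact and nonempty. We ask which compact sets arise in this way.

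\subsection{Motivation of the problem}

El Soufi, Jazar and Monneau \cite{EJM} gave an energy criterion for blow-up in a non-local version of (\ref{eq:1}). The conjecture that they formulated for $p>2$ was proved by Jazar and Kiwan \cite{JK}. In their introduction they point to a more basic gap in the theory: even for $u_t-\Delta u=u^p$, little is known about the possible blow-up sets. As an illustration they recall the question of blow-up on an ellipse.

The examples in the literature are still either finite sets, or sets such as spheres which come from a symmetry reduction (see the introduction of \cite{MZ1}). There is a structural reason for this. Every blow-up point carries its own unstable mode, namely a shift of the local blow-up time. To blow up on an infinite set one must cancel infinitely many such modes, at arbitrarily small scales. The initial datum is a poor tool for this purpose, because the heat flow damps its component of frequency $m$ by $e^{-m^2T}$.

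The geometry of the domain acts at all times, and its influence is not damped in this way. We show that this is enough to produce any closed subset of the boundary.

\subsection{Main results}

\begin{theo}\label{th:main}\textbf{(Prescribed blow-up set)}\\
Let $p>1$, let $\Omega_0\subset\R^2$ be a bounded simply connected domain of class $C^\infty$, and let $K$ be a nonempty closed subset of $\partial\Omega_0$. For every integer $k\ge1$ and every $\varepsilon>0$, there exist
\begin{itemize}
\item a domain $\Omega$ of class $C^\infty$ and a $C^\infty$ diffeomorphism $\Psi:\overline{\Omega_0}\to\overline\Omega$, holomorphic in $\Omega_0$, with $\|\Psi-\mathrm{Id}\|_{C^k(\overline{\Omega_0})}\le\varepsilon$,
\item a positive function $u_0\in C^\infty(\overline\Omega)$ with $\partial_nu_0=0$,
\end{itemize}
such that the solution of (\ref{eq:1}) satisfies
$$S(u)=\Psi(K).$$
Moreover, uniformly for $x\in\Psi(K)$,
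\begin{equation}\label{eq:rate}
u(x,t)=\big[(p-1)(T-t)\big]^{-\frac1{p-1}}\Big(1+O\big(|\log(T-t)|^{-1}\big)\Big)\quad\mbox{as }t\to T.
\end{equation}
Finally, let $\rho=\mathrm{dist}(\cdot,\partial\Omega)$. There is a smooth function $\theta\ge0$ on $\overline\Omega$, whose zero set in $\partial\Omega$ is $\Psi(K)$, such that near $\Psi(K)\times\{T\}$
\begin{equation}\label{eq:profile}
u^{1-p}\asymp T-t+\theta+\frac{\rho^2}{|\log(T-t+\theta+\rho^2)|}.
\end{equation}
\end{theo}

Here $f\asymp g$ means that $f/g$ lies between two positive constants. The map $\Psi$ preserves the topological type and the Hausdorff dimension of $K$. Taking for $\Omega_0$ a disc and $k=2$, we obtain the following.

\begin{cor}\label{cor}\textbf{(Blow-up sets in convex domains)}\\
Let $p>1$. Each of the following occurs as the blow-up set of a solution of (\ref{eq:1}) in some strictly convex domain of class $C^\infty$: a convergent infinite sequence together with its limit; a Cantor set of any prescribed Hausdorff dimension in $[0,1]$; a Cantor set of positive length; a proper closed arc of the boundary.
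\end{cor}

To our knowledge, no compact blow-up set with infinitely many connected components, or with non-integer dimension, was previously known for this equation.

\begin{rem}
The proof applies without change to $u_t-\Delta u=e^u$; see Section \ref{sec:2}. By adding dummy variables, one obtains the blow-up sets $\Psi(K)\times\overline\omega$ in cylinders $\Omega\times\omega$ of any dimension.
\end{rem}

\begin{rem}
The choice $K=\partial\Omega_0$ shows that every smooth Jordan curve, and in particular every ellipse, is a $C^\infty$ limit of blow-up sets for (\ref{eq:1}). The theorem does not give the ellipse itself, since the domain is deformed. It says nothing about the Cauchy problem in $\R^2$, nor about the non-local equation of \cite{EJM}.
\end{rem}

Let us describe the idea. After a conformal mapping to the disc, the domain enters the equation for $v=u^{1-p}/(p-1)$ only through a coefficient $e^{2\lambda}$, where $\lambda$ is harmonic. We prescribe the boundary values of $v$ at time $T$ to be a function which vanishes exactly on $K$, and we solve for $\lambda$. Formally, a perturbation of $\lambda$ of frequency $m$ changes these boundary values by a multiple of $a/m^2$. Here $a$ is the size of the second normal derivative of $v$ at the scale $1/m$. In the regime (\ref{eq:profile}), $a$ tends to zero only logarithmically, so the problem for $\lambda$ is elliptic up to a logarithmic weight. We prove estimates adapted to this weight, and we keep the solution in the regime (\ref{eq:profile}) by the maximum principle.

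\subsection{Brief review of the literature}

In one space dimension, Chen and Matano \cite{CM} proved that blow-up points are isolated, and Merle \cite{Me} showed that any finite set can be prescribed. Blow-up on a sphere goes back to Giga and Kohn \cite{GK}; see \cite{Du} for a recent construction. For the subcritical Cauchy problem in $\R^N$, Vel\'azquez \cite{Ve} proved that the blow-up set of a nonconstant solution has locally finite $(N-1)$-dimensional measure. Zaag \cite{Za1,Za2} proved that it is a $C^2$ hypersurface near nondegenerate points where it contains a continuum of codimension one. Merle and Zaag obtained restrictions near degenerate non-isolated points \cite{MZ1}, and constructed new degenerate profiles at isolated points \cite{MZ2}. Corollary \ref{cor} shows that no finiteness or manifold structure can be expected at a smooth Neumann boundary. The location of the blow-up set of (\ref{eq:1}) for large diffusion is studied in \cite{IY}. Blow-up points are prescribed by feedback controls in \cite{LZ}.

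For nonlinear wave equations, which can be solved backward from the singularity, general compact blow-up sets are known \cite{Ki,KV}. The works closest in spirit to ours are those of Simon \cite{Si2} on minimal hypersurfaces and of Tsiamis \cite{Ts} on mean curvature flow. They realize arbitrary closed singular sets by perturbing the ambient metric. Here the equation is the Euclidean one, and only the boundary moves.

We use several known ideas. The logarithmic profile is the one of \cite{HV,BK}. Our barriers for the normal derivative are two-sided variants of the auxiliary functions of Friedman and McLeod \cite{FM} and of Souplet \cite{So}. The linear estimate is proved by scaling and compactness, as in \cite{Si1}. Regularity is obtained from the implicit function theorem by the parameter trick of Angenent \cite{An}. The Schauder and $W^{2,1}_s$ estimates that we call standard can be found in \cite{LSU,Li}.

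\subsection{Organization of the article}

In Section \ref{sec:2} we reformulate the problem on the disc, regularize it, and construct a first solution. Section \ref{sec:3} deals with the linearized problem, and Section \ref{sec:4} with the a priori estimates. Theorem \ref{th:main} is proved in Section \ref{sec:5}. The appendix contains a Liouville-type result used in Section \ref{sec:3}.

\section{Reformulation and a first existence result}\label{sec:2}

\subsection{The problem in the disc}

Let $D$ be the unit disc, let $\Phi:\overline D\to\overline\Omega$ be a conformal diffeomorphism, and set $\lambda=\log|\Phi'|$. A positive function $u$ solves (\ref{eq:1}) if and only if $v=(u\circ\Phi)^{1-p}/(p-1)$ solves
\begin{equation}\label{eq:v}
J(v_t+1)=\Delta v-q\frac{|\nabla v|^2}{v}\ \mbox{ in }D,\qquad \partial_nv=0\ \mbox{ on }\partial D,\qquad J=e^{2\lambda},
\end{equation}
where $q=p/(p-1)$. We shall only use that $q>0$. For the nonlinearity $e^u$, the function $v=e^{-u\circ\Phi}$ solves (\ref{eq:v}) with $q=1$.

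Fix a Riemann map $\Phi_0$ onto $\Omega_0$. It extends to a $C^\infty$ diffeomorphism of the closures. We set $\lambda_0=\log|\Phi_0'|$ and $J_0=e^{2\lambda_0}$, and we identify $K$ with $\Phi_0^{-1}(K)\subset\partial D$.

For $|x|\ge1/e$ we write $x=e^{-d+iy}$. We extend $d$ to a smooth radial function on $\overline D$, with values in $[1,2]$ for $|x|\le1/e$. In the variables $(y,d)$, equation (\ref{eq:v}) keeps its form, with $J$ replaced by $\tilde J=e^{-2d}J$. We denote by $Y=\partial_y$ the generator of rotations. It commutes with $\Delta$ and preserves the Neumann condition.

Fix a smooth function $\chi(d)$ with values in $[0,1]$, equal to $1$ for $d\le1/2$ and to $0$ for $d\ge3/4$. Set
$$\Xi=\tfrac12d^2\exp\big(d\,\chi(d)\zeta(y)\big),\qquad \zeta=\tfrac13\,\partial_d\log\tilde J_0\big|_{d=0},\qquad \Xi_1=J_0^{-1}\Delta\Xi .$$
Then $\Xi\asymp d^2$ and $\partial_d\Xi=d+O(d^2)$. On $\partial D$ we have $\Xi_1=J_0^{-1}$ and $\partial_n\Xi=\partial_n\Xi_1=0$, the last identity being due to the choice of $\zeta$.

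We also fix $\theta_K\in C^\infty(\partial D)$, with values in $[0,1]$ and zero set $K$, such that
\begin{equation}\label{eq:thK}
|\theta_K^{(j)}|\le C_{j,\delta}\,\theta_K^{1-\delta}\qquad\mbox{for all }j\ge0,\ \delta\in(0,1/2].
\end{equation}
One can take $\theta_K=\exp(-1/\varrho)$ outside $K$, where $\varrho$ is the regularized distance to $K$ \cite[Chapter VI]{St}. This function is comparable to the distance and satisfies $|\varrho^{(j)}|\le C_j\varrho^{1-j}$.

\subsection{The regularized problem}

The small parameter is $T$. We write
$$\tau=T-t,\qquad \alpha=T^2 .$$
A pair $(\eta,\vartheta)\in(0,T]\times C^\infty(\partial D)$ is called \emph{admissible} if $\theta:=\eta+\vartheta\ge\eta/2$ and
\begin{equation}\label{eq:adm}
|\vartheta^{(j)}|\le A_{j,\delta}\,\alpha\sqrt T\,\min(T,\theta^{1-\delta})\qquad\mbox{for all }j\ge0,\ \delta\in(0,1/2].
\end{equation}
The constants $A_{j,\delta}$ are fixed in Lemma \ref{lem:first}, and depend only on $q,\Omega_0,K$. We extend $\vartheta$ to $\overline D$ as $\chi(d)\vartheta(y)$, and we keep the notation $\theta=\eta+\vartheta$. For small $T$ we have $\theta\le2T$. Define
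$$\bar v=\tau+\eta+\frac tT\,\vartheta+\alpha(\Xi-\tau\Xi_1).$$

By a \emph{solution with data $(\eta,\vartheta)$} we mean a pair $(v,\lambda)$ with the following properties. The function $\lambda\in C^\infty(\overline D)$ is harmonic, the function $v\in C^{2+\frac12,1+\frac14}(\overline D\times[0,T])$ is positive and solves (\ref{eq:v}), and
\begin{equation}\label{eq:data}
v(\cdot,0)=\bar v(\cdot,0)\ \mbox{ in }D,\qquad v(\cdot,T)=\theta\ \mbox{ on }\partial D .
\end{equation}
By standard theory, $v$ is smooth for $t>0$, and every $Y^jv$ belongs to $C^{2+\frac12,1+\frac14}$. We set
$$E=v_t+1,\qquad w=v-\bar v .$$
Note that $\partial_nw=0$, that $w(\cdot,0)=0$, and that $w(\cdot,T)=0$ on $\partial D$.

The two weights which describe the solution are
$$R=(\tau+\theta+d^2)^{1/2}\le3,\qquad a=\Big(\frac1\alpha+\log\frac9{R^2}\Big)^{-1}\le\alpha .$$
By (\ref{eq:adm}), $R$ is uniformly Lipschitz in $x$, and so is $\sqrt\theta$ in $\{d\le1/2\}$. The weight $a$ is an increasing function of $R$. For each $c>0$,
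\begin{equation}\label{eq:aalpha}
a=\alpha(1+o(1))\quad\mbox{on }\{R\ge c\sqrt T\},\quad\mbox{as }T\to0 .
\end{equation}

Let $M\ge1$ be a constant, to be fixed in Proposition \ref{pro:improve}. A solution with admissible data is called \emph{controlled} if $\|\lambda-\lambda_0\|_{C^1(\overline D)}\le1$ and
\begin{equation}\label{eq:ctrl}
\begin{array}{c}
\displaystyle v\ge\frac{\tau+\theta+ad^2}{M}\quad\mbox{and}\quad|\nabla v|\le MaR\quad\mbox{in }\overline D\times[0,T],\\[2mm]
\displaystyle E\ge\frac aM\quad\mbox{on }\partial D\times[0,T].
\end{array}
\end{equation}
Unless otherwise stated, constants $C$ depend only on $q,\Omega_0,K,M$ and on the indices $j,\delta,s$ under consideration. They never depend on $\eta$.

\begin{lem}\label{lem:second}\textbf{(Bounds on controlled solutions)}\\
Every controlled solution satisfies
\begin{equation}\label{eq:basic}
\frac{|\nabla v|}v\le\frac CR,\qquad \frac{|\nabla v|^2}v+|D^2v|+|E|\le Ca .
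\end{equation}
In $\{d\le1/2\}$, it also satisfies
\begin{equation}\label{eq:basic2}
|v_d|\le Cad,\qquad v=\theta+\tau+O\big(a(\tau+d^2)\big).
\end{equation}
\end{lem}

\noindent\textbf{Proof of Lemma \ref{lem:second}}\\
The bounds on $|\nabla v|/v$ and $|\nabla v|^2/v$ follow from (\ref{eq:ctrl}), since $v\ge aR^2/M$.

Near $\partial D$ we use the variables $(y,d)$ and extend $v$ and $\tilde J$ evenly in $d$. The equation then holds across $d=0$, with a Lipschitz coefficient. Elsewhere we use the variable $x$. Differentiating the equation, we find that $U=\nabla v$ satisfies
$$|JU_t-\Delta U|\le CR^{-1}|\nabla U|+CR^{-2}|U| ,$$
with $\tilde J$ in place of $J$ near $\partial D$.

Fix a point, and let $R_0,a_0$ be the values of $R,a$ there. On the backward parabolic cylinder of radius $cR_0$ with vertex at this point, $c$ small, we have $R\asymp R_0$, $a\asymp a_0$ and $|U|\le Ca_0R_0$. If the cylinder reaches $t=0$, then $R_0\ge c'\sqrt T$. In that case $a_0\asymp\alpha$, while $\|U(\cdot,0)\|_{W^{2,\infty}}\le C\alpha$. The rescaled $W^{2,1}_8$ estimate and the Sobolev embedding give $|D^2v|\le Ca_0$ at the vertex. The bound on $E$ then follows from the equation.

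To obtain (\ref{eq:basic2}), integrate $v_{dd}$ from $d=0$, and integrate $v_t=E-1$ along $\partial D$ from $t=T$. Here we use that $a$ increases with $d$ and with $\tau$. \qed

\begin{lem}\label{lem:first}\textbf{(A first solution and a path of data)}\\
There are constants $A_{j,\delta}$ and $M_0$, depending only on $q,\Omega_0,K$, such that the following holds for small $T$. For some $\vartheta_0$, there is a solution with data $(T,\vartheta_0)$ which is controlled whenever $M\ge M_0$. Moreover, all the data on the path
\begin{equation}\label{eq:path}
\big(T,(1-\sigma)\vartheta_0+\sigma e^{-1/T}\theta_K\big),\ \ 0\le\sigma\le1,\quad\mbox{followed by}\quad\big(\eta,e^{-1/T}\theta_K\big),\ \ T\ge\eta>0,
\end{equation}
are admissible.
\end{lem}

\noindent\textbf{Proof of Lemma \ref{lem:first}}\\
Take $\lambda=\lambda_0$, and look for $v=\tau+T+\alpha W$ with $W=\Xi-\tau\Xi_1+Z$. We need $Z(\cdot,0)=0$, $\partial_nZ=0$ and
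$$J_0Z_t-\Delta Z=-\tau\Delta\Xi_1-\frac{q\,\alpha\,|\nabla W|^2}{\tau+T+\alpha W}.$$
Recall that $\alpha=T^2$. On the unit ball of $C^{2+\frac12,1+\frac14}$, the right-hand side, as a map into $C^{\frac12,\frac14}$, has size and Lipschitz constant $O(T^{3/4})$. The Schauder constant is uniform for $T\le1$. So the contraction principle gives a solution $Z$ of norm $O(T^{3/4})$.

Applying $Y^j$, we find by induction that $Y^jZ$ has norm at most $C_jT^{3/4}$. Integration in time gives $|Y^jZ|\le C_jT^{7/4}$. We put $\vartheta_0=\alpha Z(\cdot,T)|_{\partial D}$. Since $R^2\ge T/2$ here, (\ref{eq:ctrl}) follows from (\ref{eq:aalpha}) and the properties of $\Xi$ and $\Xi_1$.

On the first part of the path we have $\theta\ge T/2$ and $|\vartheta^{(j)}|\le C_j\alpha T^{3/2}$. On the second part, (\ref{eq:thK}) gives both $|\vartheta^{(j)}|\le C_je^{-1/T}$ and $|\vartheta^{(j)}|\le C_{j,\delta}\,e^{-\delta/T}\theta^{1-\delta}$. In both cases (\ref{eq:adm}) holds, with constants independent of $T$. \qed

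\section{The linearized problem}\label{sec:3}

Throughout this section, $(v,\lambda)$ is a controlled solution. The linearization of (\ref{eq:v}) with respect to $v$ is
$$\cL=J\partial_t-\Delta+2q\frac{\nabla v}{v}\cdot\nabla-q\frac{|\nabla v|^2}{v^2}.$$
We consider pairs $(\psi,\mu)$, where $\psi\in C^{2+\frac12,1+\frac14}$ and $\mu$ is bounded and harmonic in $D$, such that
\begin{equation}\label{eq:lin}
\cL\psi+2JE\mu=f,\qquad \partial_n\psi=0,\qquad \psi(\cdot,0)=0,\qquad \psi(\cdot,T)|_{\partial D}=0 .
\end{equation}
Set
$$r=(\tau+d^2)^{1/2},\qquad \hat r=\min(1,r/\sqrt T),\qquad \hat d=\min(1,d/\sqrt T),\qquad a^T(x)=a(x,T).$$
To a point $P$ with $r(P)>0$ we attach the length $\ell=\sqrt T\,\hat r(P)$. We denote by $Q_P$ the part of $\overline D\times[0,T]$ inside the backward parabolic cylinder of radius $c\ell$ with vertex $P$. The constant $c$ is small and fixed, so that $r\asymp r(P)$ on $Q_P$. We define
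$$\|f\|_{\delta,s}=\sup_P\ \hat r(P)^\delta\Big(\ell^{-4}\int_{Q_P}|f|^s\Big)^{1/s},\qquad
N_\delta(\psi,\mu)=\sup\frac{|\psi|}{T\,\hat r^{\,2-\delta}}+\sup\,a^T\hat d^{\,\delta}|\mu| .$$
The quantity $N_\delta(\psi,\mu)$ is finite, because the boundary and terminal conditions give $\psi=O(r^2)$.

\begin{pro}\label{pro:lin}\textbf{(Weighted estimate)}\\
Let $s\ge8$ and $0<\delta\le1/10$, with $\delta s<1$. Consider the estimate
\begin{equation}\label{eq:est}
N_\delta(\psi,\mu)+\sup\frac{|\nabla\psi|}{\sqrt T\,\hat r^{\,1-\delta}}+\|\psi_t\|_{\delta,s}\le C\|f\|_{\delta,s}
\end{equation}
for solutions of (\ref{eq:lin}).

\noindent(i) There is $T(\delta,s)>0$ such that (\ref{eq:est}) holds, with $C$ independent of $T$, whenever $T\le T(\delta,s)$. The same is true if the equation in (\ref{eq:lin}) is replaced by
\begin{equation}\label{eq:lin0}
J_0\psi_t-\Delta\psi+2\hat JE\mu=f,\qquad\mbox{where }\ \hat J=\int_0^1e^{2(1-\sigma)\lambda_0+2\sigma\lambda}\,d\sigma .
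\end{equation}
(ii) Let $T\le T_1:=T(1/10,8)$ be fixed. Then (\ref{eq:est}) holds for all $(\delta,s)$ as above, with a constant which may depend on $T$, but not on the controlled solution.
\end{pro}

\noindent\textbf{Proof of Proposition \ref{pro:lin}}\\
We write the proof for (\ref{eq:lin}). It applies verbatim to (\ref{eq:lin0}), because $J_0$ and $\hat J$ are also uniformly Lipschitz and bounded below.

\medskip\noindent\textbf{Step 1: reduction to the estimate of $N_\delta$.}\\
We have
$$\frac a{a^T}=1+a\log\frac{R^2}{\theta+d^2}\le1+\log\frac{r^2}{d^2},\qquad\mbox{and}\qquad \frac rd\le\sqrt2\,\frac{\hat r}{\hat d}.$$
By (\ref{eq:basic}) and the condition $\delta s<1$, this gives $\|E\mu\|_{\delta,s}\le CN_\delta$. On $Q_P$ we have $|\nabla v|/v\le C/\ell$. So the rescaled local $W^{2,1}_s$ estimates apply, and since $s>4$ they also control the gradient:
\begin{equation}\label{eq:loc}
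\sup\frac{|\nabla\psi|}{\sqrt T\,\hat r^{\,1-\delta}}+\|\psi_t\|_{\delta,s}+\|D^2\psi\|_{\delta,s}\le C\big(N_\delta+\|f\|_{\delta,s}\big).
\end{equation}
It remains to bound $N_\delta$. We argue by contradiction. Consider a sequence of controlled solutions, and of solutions of (\ref{eq:lin}), with $N_\delta=1$ and $\|f\|_{\delta,s}\to0$. In case (i) we assume that $T\to0$, and in case (ii) that $T$ is fixed. We pass to subsequences without further mention.

\medskip\noindent\textbf{Step 2: the coefficients at a small scale.}\\
Let $y_n$ be points of $\partial D$, and let $\ell_n\le\sqrt T$ be lengths. In case (ii) we assume that $\ell_n\to0$; in case (i) this is automatic. We use the rescaled variables
$$\frac{y-y_n}{\ell_n},\qquad\frac d{\ell_n},\qquad\frac{t-T}{\ell_n^2}.$$
The rescaled domains converge to $\{d\ge0,\ -\Theta\le t\le0\}$, where $\Theta=\lim T/\ell_n^2\in[1,\infty]$. Let $R_n,a_n$ be the values of $R,a$ at $y=y_n$, $d=\ell_n$, $t=T$. Then
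$$\varepsilon_n:=a_n\ell_n/R_n\to0 .$$
In case (i) this holds because $a_n\le\alpha$. In case (ii), either $R_n\ge\sqrt{\ell_n}$, or $a_n\le1/|\log\ell_n|$.

On compact subsets of the rescaled region $\{r>0\}$, we have $R\asymp R_n$ and $|R-R_n|\le C\ell_n$. Hence
\begin{equation}\label{eq:slow}
|a_n/a-1|\le C\varepsilon_n\to0 .
\end{equation}
On compact subsets of the rescaled region $\{\tau>0\}$, we have in addition $v\ge cR_n^2$. Hence
\begin{equation}\label{eq:vanish}
\ell_n\frac{|\nabla v|}{v}\le C\varepsilon_n\to0,\qquad \frac{\ell_n^2}{a_n}\,\frac{|\nabla v|^2}{v^2}\le C\varepsilon_n\to0 .
\end{equation}

We claim that $E/a_n$ converges to a positive constant, locally uniformly in $\{\tau>0\}$. Differentiating (\ref{eq:v}) in time gives
$$\cL E=-q\frac{|\nabla v|^2}{v^2},\qquad\partial_nE=0 .$$
By (\ref{eq:basic}), (\ref{eq:slow}), (\ref{eq:vanish}) and parabolic regularity, $E/a_n$ converges to a bounded solution $e$ of a heat equation with constant coefficients in the half-plane, with the Neumann condition. If $\Theta=\infty$, then $e$ is constant by the Liouville theorem.

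If $\Theta<\infty$, we are in case (i), and $a_n/\alpha\to1$. The initial values
$$\frac{E(\cdot,0)}{a_n}=\frac1{a_nJ}\Big(\Delta\bar v-q\frac{|\nabla\bar v|^2}{\bar v}\Big)(\cdot,0)$$
then converge locally uniformly to the constant $\lim1/J(y_n)$. So $e$ is again constant. In both cases $e\ge1/M$, by the last condition in (\ref{eq:ctrl}).

\medskip\noindent\textbf{Step 3: every limit at the boundary is zero.}\\
Let $\hat\ell_n=\ell_n/\sqrt T$. In the rescaled variables, consider
$$\psi_n=\ell_n^{-2}\hat\ell_n^{\,\delta}\,\psi,\qquad\mu_n=a_n\hat\ell_n^{\,\delta}\,\mu .$$
By (\ref{eq:loc}), $\psi_n$ is bounded in $W^{2,1}_s$ on compact subsets of $\{r>0\}$. It therefore converges uniformly on these sets to some $\psi_\infty$. By (\ref{eq:slow}), the harmonic functions $\mu_n$ converge locally uniformly in $\{d>0\}$ to some $\mu_\infty$. The normalization $N_\delta=1$ gives
$$|\psi_\infty|\le\min(d^2-t,\Theta)^{1-\delta/2},\qquad|\mu_\infty|\le\min(d,\sqrt\Theta)^{-\delta}.$$
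The rescaled terms $E\mu$ are locally bounded in $L^s$ and converge almost everywhere. Using Step 2, we obtain
$$J_*\partial_t\psi_\infty-\Delta\psi_\infty=-2J_*e\,\mu_\infty,\qquad\partial_d\psi_\infty|_{d=0}=0,$$
with a constant $J_*>0$. If $\Theta<\infty$, we also have $\psi_\infty(\cdot,-\Theta)=0$. Proposition \ref{pro:liouville} shows that $\psi_\infty=0$ and $\mu_\infty=0$.

\medskip\noindent\textbf{Step 4: conclusion in case (i).}\\
For any points $x_n$ with $d(x_n)\le\sqrt T$, we apply Step 3 at the projection of $x_n$ on $\partial D$, with $\ell_n=d(x_n)$. This shows that $a^T\hat d^{\,\delta}|\mu|\to0$ uniformly on $\{d\le\sqrt T\}$. By the maximum principle for $\mu$ and by (\ref{eq:aalpha}), the same holds in all of $D$.

Since $N_\delta=1$, there are points $P_n$ at which $|\psi|\ge\frac12T\hat r^{\,2-\delta}$. If $d(P_n)/\sqrt T$ is bounded, Step 3 with $\ell_n=\sqrt T\,\hat r(P_n)$ gives a contradiction. If $d(P_n)/\sqrt T\to\infty$, we rescale by $\sqrt T$ around $P_n$. The lower order coefficients tend to zero by (\ref{eq:basic}), and $E\mu$ tends to zero. So $\psi/T$ converges to a nonzero bounded solution of a heat equation in the whole plane, with zero initial value. This is impossible.

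\medskip\noindent\textbf{Step 5: conclusion in case (ii).}\\
We have $\|f\|_{1/10,8}\le C\|f\|_{\delta,s}\to0$. By (i), it follows that $N_{1/10}\to0$. Hence the points at which one of the two expressions in $N_\delta$ exceeds $1/3$ satisfy $\hat r\to0$, respectively $\hat d\to0$. Step 3 applies at these points, with $\ell_n\to0$, and gives a contradiction. \qed

\begin{pro}\label{pro:open}\textbf{(Local solvability)}\\
Let $T\le T_1$, and let $(v,\lambda)$ be a controlled solution with data $(\eta,\vartheta)$. For all data close to $(\eta,\vartheta)$ in $\R\times C^\infty(\partial D)$, there is a solution $(v',\lambda')$. It converges to $(v,\lambda)$ in $C^{2+\frac12,1+\frac14}\times C^\infty$ as the data converge to $(\eta,\vartheta)$.
\end{pro}

\noindent\textbf{Proof of Proposition \ref{pro:open}}\\
Let $\mathcal H$ be the space of harmonic functions in $C^{1/2}(\overline D)$. Consider the pairs $(\lambda',v_0')\in\mathcal H\times C^{2+\frac12}(\overline D)$, with $\partial_nv_0'=0$, for which (\ref{eq:v}) has a positive solution $v'$ on $[0,T]$ with initial value $v_0'$. By the Schauder estimates and the implicit function theorem, these pairs form an open set, on which $v'$ depends smoothly on $(\lambda',v_0')$. We obtain a smooth map
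$$\cF(\lambda',v_0')=v'(\cdot,T)|_{\partial D}\in C^{2+\frac12}(\partial D).$$
Its differential with respect to $\lambda'$, at the given solution, is $\mathcal D\mu=\psi(\cdot,T)|_{\partial D}$, where
$$\cL\psi=m\mu,\qquad m:=-2JE,\qquad\partial_n\psi=0,\qquad\psi(\cdot,0)=0 .$$
By Proposition \ref{pro:lin}, $\mathcal D$ is injective.

We claim that $\mathcal D$ is Fredholm of index zero. Let $G=(1-\Delta)^{-1}$, with the Neumann condition. The coefficients of $\cL$ and the function $m$ are smooth for $t\ge T/2$. On this interval, $\cL(\psi-G(m\mu))$ is therefore Lipschitz in $(x,t)$, with norm at most $C\|\mu\|_{\mathcal H}$. Here the constants may depend on the given solution. Thus $(\psi-G(m\mu))(\cdot,T)$ is bounded in $C^{2+\frac34}$. By elliptic regularity, the same is true of $G(m\mu)-mG\mu$ at $t=T$.

So, modulo compact operators, $\mathcal D\mu=m(\cdot,T)\,(G\mu)|_{\partial D}$. The factor $m(\cdot,T)$ does not vanish on $\partial D$, by (\ref{eq:ctrl}). Again modulo compact operators, we may replace $G$ by the inverse of the Neumann operator $-\Delta$ on functions of zero mean. For $j\ne0$, this inverse maps $|x|^{|j|}e^{ijy}$ to a function with boundary value
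$$\frac{e^{ijy}}{2|j|(|j|+1)} .$$
This Fourier multiplier is an isomorphism from $C^{1/2}(\partial D)$ onto $C^{2+\frac12}(\partial D)$, modulo constants. The claim follows, and $\mathcal D$ is an isomorphism.

The implicit function theorem now gives a smooth map $\Lambda$ such that $\lambda'=\Lambda(v_0',\theta')$ is the only solution of $\cF(\lambda',v_0')=\theta'$ near $\lambda$. It remains to prove that $\lambda'$ is smooth. Let $\mathcal R_\sigma$ be the rotation of angle $\sigma$. Since $\lambda$ is smooth, $\lambda'\circ\mathcal R_\sigma$ is close to $\lambda$ in $\mathcal H$ for small $\sigma$. Since $\cF$ commutes with rotations, uniqueness gives
$$\lambda'\circ\mathcal R_\sigma=\Lambda(v_0'\circ\mathcal R_\sigma,\theta'\circ\mathcal R_\sigma).$$
For smooth data, the right-hand side is a smooth function of $\sigma$ with values in $\mathcal H$. Hence all the $Y^j\lambda'$ belong to $\mathcal H$ and depend continuously on the data. As $\lambda'$ is harmonic, this proves the proposition. \qed

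\section{A priori estimates}\label{sec:4}

The aim of this section is to show that a controlled solution satisfies (\ref{eq:ctrl}) with a better constant when $T$ is small. We work with sequences of controlled solutions. The symbols $O$ and $o$ refer to these sequences, and are uniform in $(x,t)$.

\begin{lem}\label{lem:zero}\textbf{(Distance to the approximate solution)}\\
Along any sequence of controlled solutions with $T\to0$,
$$w=o(\alpha T),\qquad\nabla w=o(\alpha\sqrt T),\qquad\|\lambda-\lambda_0\|_{L^2(D)}\to0 .$$
\end{lem}

\noindent\textbf{Proof of Lemma \ref{lem:zero}}\\
By (\ref{eq:adm}), we have
$$\bar f:=J_0(\bar v_t+1)-\Delta\bar v=\frac{J_0\vartheta}T-\frac tT\Delta\vartheta+\alpha\tau\Delta\Xi_1=O(\alpha\sqrt T).$$
Since $J-J_0=2\hat J(\lambda-\lambda_0)$, the pair $(w,\lambda-\lambda_0)$ solves (\ref{eq:lin0}) with $f=-q|\nabla v|^2/v-\bar f$.

On a cylinder $Q_P$ we have $d^2\le C\ell^2/T$, that is, $\alpha d^2\le CT\ell^2$. So (\ref{eq:ctrl}) gives
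$$\frac{|\nabla v|^2}v\le\frac{Ca^2R^2}{\tau+\theta+ad^2}\le C\alpha\Big(\alpha+\frac{T\ell^2}{\tau+T\ell^2}\Big)\quad\mbox{on }Q_P .$$
Integrating in time, we get $\|f\|_{1/10,8}\le C\alpha T^{1/8}$. Proposition \ref{pro:lin}(i) gives the bounds on $w$ and $\nabla w$. We also have
\begin{equation}\label{eq:log}
\frac\alpha a\le C(1+|\log\hat d|)\quad\mbox{at all times}.
\end{equation}
Hence the same proposition gives $|\lambda-\lambda_0|\le o(1)(1+d^{-1/5})$. \qed

\begin{lem}\label{lem:tan}\textbf{(Tangential derivatives)}\\
Consider a sequence of controlled solutions for which either $T\to0$, or $T\le T_1$ is fixed. Then, for all $j\ge1$ and $0<\delta\le1/10$,
\begin{equation}\label{eq:tan}
N_\delta(Y^jw,Y^j\lambda)=O(\alpha).
\end{equation}
In particular, $\lambda$ is bounded in $C^\infty(\overline D)$.
\end{lem}

\noindent\textbf{Proof of Lemma \ref{lem:tan}}\\
Let us say that a sequence of functions is \emph{tame} if it is bounded in $\|\cdot\|_{\delta,s}$ for all $\delta>0$ and $s<\infty$. By H\"older's inequality, products of tame sequences are tame. A sequence which is $O(\hat d^{-\delta})$ for every $\delta>0$ is tame. By (\ref{eq:ctrl}), (\ref{eq:basic}) and (\ref{eq:log}), the following quantities are therefore tame:
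$$\frac{\alpha R^2}v,\qquad\frac{\nabla v}{\alpha R},\qquad\frac E\alpha .$$
Next, (\ref{eq:adm}) and the inequality $R\ge\sqrt T\,\hat r$ give, for all $j\ge1$ and $\delta>0$,
\begin{equation}\label{eq:vbar}
|Y^j\bar v|\le C\alpha R^2\hat r^{-\delta},\qquad|\nabla Y^j\bar v|\le C\alpha R,\qquad|\partial_tY^j\bar v|+|\Delta Y^j\bar v|\le C\alpha .
\end{equation}
In view of (\ref{eq:basic}), it follows that $\alpha^{-1}\cL Y^j\bar v$ is tame.

We prove by induction on $j\ge1$ that (\ref{eq:tan}) holds and that
\begin{equation}\label{eq:ind}
Y^j\lambda,\qquad\frac{Y^jv}{\alpha R^2},\qquad\frac{\nabla Y^jv}{\alpha R},\qquad\frac{Y^jE}\alpha\qquad\mbox{are tame.}
\end{equation}
Applying $Y^j$ to (\ref{eq:v}), we obtain $\cL Y^jv+2JE\,Y^j\lambda=g_j$. Here $g_1=0$, and $g_j$ is a linear combination of terms of the two forms
$$J\;Y^{i_0}E\prod_{\nu\ge1} Y^{i_\nu}\lambda,\qquad\qquad\frac{\nabla Y^{i_0}v\cdot\nabla Y^{i_0'}v}{v}\prod_{\nu\ge1}\frac{Y^{i_\nu}v}v ,$$
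in which all the indices are less than $j$, and $i_\nu\ge1$ for $\nu\ge1$. By the induction hypothesis, $g_j/\alpha$ is tame.

The pair $(Y^jw,Y^j\lambda)$ thus solves (\ref{eq:lin}) with $f=g_j-\cL Y^j\bar v$, and $f/\alpha$ is tame. We apply Proposition \ref{pro:lin}, part (i) if $T\to0$ and part (ii) if $T$ is fixed, with $s$ arbitrarily large and $\delta$ arbitrarily small. This gives (\ref{eq:tan}). Together with (\ref{eq:log}) and (\ref{eq:vbar}), it also gives (\ref{eq:ind}).

Finally, (\ref{eq:tan}) and (\ref{eq:log}) show that every $Y^j\lambda$ is bounded in $L^2(D)$. Since $\lambda$ is harmonic and bounded, its Fourier coefficients decay faster than any power, uniformly along the sequence. \qed

The preceding estimates lose a small power of $\hat r$, so they do not detect the logarithm in $a$. This is the role of the next lemma. Let $J_-$ and $J_+$ be positive lower and upper bounds for $\tilde J$ on $\{d\le1\}$, valid whenever $|\lambda-\lambda_0|\le1$. Fix
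$$0<c_-<\min\Big(1,\frac{J_-}{2q}\Big),\qquad c_+>\max\Big(1,\frac{J_+}{2q}\Big).$$
These constants do not depend on $M$.

\begin{lem}\label{lem:normal}\textbf{(Two-sided bound on the normal derivative)}\\
Along any sequence of controlled solutions with $T\to0$, we eventually have
$$\tfrac12c_-\,ad\le v_d\le2c_+\,ad\qquad\mbox{in }\{d\le\sqrt T\}.$$
\end{lem}

\noindent\textbf{Proof of Lemma \ref{lem:normal}}\\
We work in $\{d\le\sqrt T\}$, where $\nabla$ and $\Delta$ now refer to the variables $(y,d)$. Set
$$Z=v_d,\qquad F=\Big(\frac1\alpha+\log\frac1v\Big)^{-1},\qquad\cP=\tilde J\partial_t-\Delta+2q\frac{\nabla v}v\cdot\nabla .$$
Since $aR^2/M\le v\le CR^2$, we have $F=a(1+o(1))$. By (\ref{eq:ctrl}) and Lemma \ref{lem:second},
\begin{equation}\label{eq:aux}
|Z|\le CdF,\qquad d^2F\le Cv,\qquad|\nabla v|^2\le CF^2(v+d^2)\le CFv .
\end{equation}
Introduce the two positive quantities
$$X_1=\frac{dF^2}v,\qquad X_2=\frac{d^3F^3}{v^2}\le CX_1 .$$
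Differentiating the equation with respect to $d$ gives $\cP Z=q|\nabla v|^2v^{-2}Z-\tilde J_dE$. Hence
\begin{equation}\label{eq:PZ}
|\cP Z|\le C_0(F+X_2)+o(X_1)
\end{equation}
for some constant $C_0$.

We have $\cP v=-\tilde J+q|\nabla v|^2/v=-\tilde J+O(F)$. For any function $B(d,v)$,
$$\cP B=B_v\,\cP v+2q\frac ZvB_d-B_{dd}-2B_{dv}Z-B_{vv}|\nabla v|^2 ,$$
where the subscripts of $B$ denote partial derivatives in its two arguments. As a function of $v$, $F$ satisfies $F'=F^2/v$ and $F''=O(F^2/v^2)$. Using (\ref{eq:aux}), together with $d\to0$ and $F\to0$, we find
\begin{align*}
\cP(dF)&=X_1\Big(2q\frac Z{dF}-\tilde J+o(1)\Big),\\
\cP(d^2F)&=-2F+o(X_1),\\
\cP\Big(\frac{d^3F^3}v\Big)&=\tilde JX_2+o(X_1).
\end{align*}
Choose $C_1>C_0\max(1,1/J_-)$, and define
$$B_\pm=c_\pm\,dF\pm C_1\Big(\frac{d^3F^3}v-d^2F\Big).$$
By (\ref{eq:aux}), we have $B_\pm=dF\,(c_\pm+o(1))$. At any point where $d>0$ and $Z\ge B_+$, the above formulas and (\ref{eq:PZ}) give
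$$\cP(B_+-Z)\ge c_+X_1\big(2qc_+-J_+-o(1)\big)+C_1(J_-X_2+2F)-C_0(F+X_2)>0 .$$
At any point where $d>0$ and $Z\le B_-$, they give
$$\cP(B_--Z)\le c_-X_1\big(2qc_--J_-+o(1)\big)-C_1(J_-X_2+2F)+C_0(F+X_2)<0 .$$
So neither $Z-B_+$ nor $B_--Z$ can reach a positive maximum outside the parabolic boundary of the region.

On $\{d=0\}$ we have $Z=B_\pm=0$. On $\{t=0\}$, the definition of $\bar v$ gives $Z=\alpha d(1+o(1))$. On $\{d=\sqrt T\}$, the same holds by Lemma \ref{lem:zero}. On these last two sets, $F=\alpha(1+o(1))$ by (\ref{eq:aalpha}). Since $c_-<1<c_+$, we have $B_-\le Z\le B_+$ on the whole parabolic boundary, and therefore everywhere. \qed

\begin{pro}\label{pro:improve}\textbf{(Improvement of the control)}\\
There is $M\ge M_0$, depending only on $q,\Omega_0,K$, with the following property. Given $k\ge1$ and $\varepsilon\in(0,1/2]$, if $T$ is small enough, then every controlled solution satisfies (\ref{eq:ctrl}) with $M/2$ in place of $M$, and
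$$\|\lambda-\lambda_0\|_{C^k(\overline D)}\le\varepsilon .$$
\end{pro}

\noindent\textbf{Proof of Proposition \ref{pro:improve}}\\
Let $M$ be arbitrary for the moment, and consider any sequence of controlled solutions with $T\to0$. Lemmas \ref{lem:zero} and \ref{lem:tan} show that $\lambda\to\lambda_0$ in $C^\infty(\overline D)$. It suffices to prove that the three inequalities (\ref{eq:ctrl}) eventually hold with a constant which does not depend on $M$.

\medskip\noindent\textbf{First case: $d\ge\sqrt T$.}\\
By Lemma \ref{lem:zero} and (\ref{eq:adm}),
$$v=\theta+\tau(1+o(1))+\alpha\Xi+o(\alpha d^2),\qquad\nabla v=\alpha\nabla\Xi+o(\alpha d).$$
Since $a=\alpha(1+o(1))$ here, the first two inequalities hold with a constant depending only on $\Xi$.

\medskip\noindent\textbf{Second case: $d\le\sqrt T$.}\\
On $\partial D$ we have $v\ge\theta+\tau/2$, by (\ref{eq:basic2}). When $d$ is divided by two, $a$ is divided by at most two. Integrating the lower bound of Lemma \ref{lem:normal}, we get
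$$v\ge\theta+\frac\tau2+\frac{c_-}{16}\,ad^2 .$$
Let $j\in\{1,2\}$. By (\ref{eq:tan}), we have $|Y^jw|\le C\alpha T\hat r^{\,3/2}\le C\alpha R^{3/2}$. By (\ref{eq:adm}), we have $|Y^j\bar v|\le C\alpha R^{3/2}$. Since $R\le2\sqrt T$ and $\alpha/a\le1+\log(9/R^2)$, it follows that
$$|Yv|+|Y^2v|=o(aR).$$
With the upper bound of Lemma \ref{lem:normal}, this gives $|\nabla v|\le3c_+aR$. Finally, on $\partial D$ the same lemma gives $v_{dd}\ge c_-a/2$, so that
$$JE=v_{dd}+Y^2v-q\frac{(Yv)^2}v\ge\Big(\frac{c_-}2-o(1)\Big)a .$$

The constants obtained in both cases are independent of $M$. We fix $M\ge M_0$ larger than twice each of them. \qed

\section{Blow-up: proof of Theorem \ref{th:main}}\label{sec:5}

Let $M$ be given by Proposition \ref{pro:improve}. Let $k'\ge1$ and $\varepsilon'\in(0,1/2]$ be parameters, to be chosen in Step 3. Fix $T\le T_1$ so small that Lemma \ref{lem:first} applies, and that Proposition \ref{pro:improve} applies with $(k',\varepsilon')$.

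\medskip\noindent\textbf{Step 1: there is a controlled solution at every point of the path (\ref{eq:path}).}\\
The set of points of the path which carry a controlled solution is nonempty, by Lemma \ref{lem:first}.

This set is open. Indeed, by Proposition \ref{pro:improve}, a controlled solution satisfies all the defining inequalities strictly. Since $\eta>0$, the weights are positive and continuous on $\overline D\times[0,T]$. So the nearby solutions given by Proposition \ref{pro:open} are controlled.

It is also closed. Consider a sequence of controlled solutions whose data converge to a point of the path. By Lemma \ref{lem:tan}, $\lambda$ is bounded in $C^\infty(\overline D)$. By (\ref{eq:ctrl}) and Lemma \ref{lem:second}, $v$ is bounded away from zero, and $v$, $\nabla v$, $D^2v$, $v_t$ are bounded. The Schauder estimates then give a subsequence which converges to a controlled solution. Since the path is connected, the claim follows.

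\medskip\noindent\textbf{Step 2: the limit $\eta\to0$.}\\
Take controlled solutions $(v_n,\lambda_n)$ with data $(\eta_n,e^{-1/T}\theta_K)$, where $\eta_n\to0$. By Lemma \ref{lem:tan}, a subsequence of $\lambda_n$ converges in $C^\infty(\overline D)$ to a harmonic function $\lambda$, with $\|\lambda-\lambda_0\|_{C^{k'}}\le\varepsilon'$. The functions $v_n$ are uniformly bounded and uniformly Lipschitz, by Lemma \ref{lem:second}. So we may also assume that they converge uniformly on $\overline D\times[0,T]$ to a function $v$.

Let $R$ and $a$ now denote the weights associated with $\theta=e^{-1/T}\chi\,\theta_K$. The zero set of $R$ is exactly $K\times\{T\}$. Passing to the limit in (\ref{eq:ctrl}) and (\ref{eq:basic2}), we get
\begin{equation}\label{eq:lim}
\begin{array}{ll}
v\ge M^{-1}(\tau+\theta+ad^2)&\mbox{in }\overline D\times[0,T],\\[1mm]
v=\theta+\tau+O\big(a(\tau+d^2)\big)&\mbox{in }\{d\le1/2\}.
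\end{array}
\end{equation}
In particular, $v$ vanishes on $K\times\{T\}$ and nowhere else. By the Schauder estimates, $v$ is a classical solution of (\ref{eq:v}) for $t<T$. Its initial value $T+\alpha(\Xi-T\Xi_1)$ is smooth and positive, and satisfies the Neumann condition.

\medskip\noindent\textbf{Step 3: return to the original variables.}\\
Let $H$ be the holomorphic function in $D$ with real part $\lambda-\lambda_0$ and with $H(0)\in\R$. It is smooth in $\overline D$. Define $\Phi$ by
$$\Phi(0)=\Phi_0(0),\qquad\Phi'=\Phi_0'\,e^H .$$
Then $\log|\Phi'|=\lambda$. Take $k'=k+1$. If $\varepsilon'$ is small enough, $\Phi$ is as close as we wish to $\Phi_0$ in $C^k(\overline D)$. It is therefore a diffeomorphism of $\overline D$ onto the closure of a smooth domain $\Omega$, and $\Psi=\Phi\circ\Phi_0^{-1}$ satisfies $\|\Psi-\mathrm{Id}\|_{C^k}\le\varepsilon$.

The function
$$u=\big[(p-1)\,v\circ\Phi^{-1}\big]^{-\frac1{p-1}}$$
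solves (\ref{eq:1}) on $[0,T)$. Since $v$ is continuous on $\overline D\times[0,T]$ and vanishes exactly on $K\times\{T\}$, the solution $u$ blows up at time $T$, exactly on $\Psi(K)$. Finally, $a\asymp1/|\log R|$ as $R\to0$, and $d\asymp\rho\circ\Phi$ near $\partial D$. So (\ref{eq:rate}) and (\ref{eq:profile}) follow from (\ref{eq:lim}), with $\theta\circ\Phi^{-1}$ in the role of $\theta$. \qed

\section{Appendix: proof of a Liouville-type result}

In this section, $\Pi=\{(y,d)\in\R^2:\ d>0\}$.

\begin{pro}\label{pro:liouville}\textbf{(Uniqueness for the model problem)}\\
Let $0<\delta<1$, $\Theta\in[1,\infty]$, $c_1>0$ and $c_2\ne0$. Let $\mu(y,d)$ be harmonic in $\Pi$. Let $\psi$ be continuous on $\overline\Pi\times(-\Theta,0]$ and locally of class $W^{2,1}_2$ in $\overline\Pi\times(-\Theta,0)$. Assume that
$$c_1\psi_t-\Delta\psi=c_2\mu,\qquad\psi_d|_{d=0}=0,$$
$$|\psi|\le\min(d^2-t,\Theta)^{1-\delta/2},\qquad|\mu|\le\min(d,\sqrt\Theta)^{-\delta}.$$
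If $\Theta<\infty$, assume also that $\psi$ takes the initial value $0$ at $t=-\Theta$. Then $\psi=0$ and $\mu=0$.
\end{pro}

\noindent\textbf{Proof of Proposition \ref{pro:liouville}}\\
\textbf{First case: $\Theta=\infty$.}\\
For $h>0$, extend $\psi(\cdot,t)-\psi(\cdot,t-h)$ evenly in $d$. This is an ancient solution of a homogeneous heat equation in $\R^2$, with parabolic growth of order less than $2$. By the interior estimates, it is an affine function of $(y,d)$, independent of $t$. Being even in $d$ and bounded in $y$, it is constant. Hence $\psi_t$ is constant, and the sublinear growth in $t$ forces $\psi_t=0$.

It follows that $-\Delta\psi=c_2\mu$ and $|\psi|\le d^{2-\delta}$. So $\psi$ is biharmonic in $\Pi$, with $\psi=\psi_d=0$ on $\partial\Pi$. Let $B_L^+$ denote the half-disc of radius $L$ centered at the origin. The boundary estimate for the Dirichlet problem for $\Delta^2$ \cite{ADN} gives
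$$\sup_{B_L^+}|D^2\psi|\le CL^{-2}\sup_{B_{2L}^+}|\psi|\le CL^{-\delta}.$$
Letting $L\to\infty$, we get $D^2\psi=0$. Hence $\psi=0$ and $\mu=0$.

\medskip\noindent\textbf{Second case: $\Theta<\infty$.}\\
After a convolution in $y$ with an arbitrary test function, we may assume that $\mu_{dd}=-\mu_{yy}=O(d^{-\delta})$ near $d=0$. Then $\mu$ is bounded in $\Pi$, so it is the Poisson integral of a function $\mu_0\in L^\infty(\R)$.

The bound on $\psi$ gives $\psi(y,0,0)=0$. By Duhamel's formula for the Neumann problem, this reads $\kappa*\mu_0=0$, where
$$\widehat\kappa(\xi)=\int_0^{\Theta/c_1}\!\!\int_0^\infty\frac1{\sqrt{\pi\sigma}}\exp\Big(-\frac{z^2}{4\sigma}-\sigma\xi^2-|\xi|z\Big)\,dz\,d\sigma .$$
The kernel $\kappa$ is a superposition, with finite total mass, of convolutions of Gaussian and Poisson kernels. So it belongs to $L^1(\R)$. Its Fourier transform is positive everywhere. By Wiener's Tauberian theorem \cite[Chapter 9]{Ru}, the translates of such a kernel span a dense subspace of $L^1(\R)$. Therefore $\mu_0=0$. Thus $\mu=0$, and $\psi=0$ by uniqueness of bounded solutions. \qed

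\end{document}
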